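\documentclass[12pt]{amsart}
\usepackage[hmargin=0.8in,height=8.6in]{geometry}
\usepackage{amssymb,amsthm,times}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{assump}[theorem]{Assumptions}
\newcommand{\R}{\mathbb{R}}
\newcommand{\diff}{\,{\rm d}}
\newcommand{\Ind}{\mathbf{1}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cO}{\mathcal{O}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\begin{document}

\title[Optimal domains in a convex box]{Convexity and uniqueness of optimal domains for the first Dirichlet eigenvalue in a convex box}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the minimization of the first Dirichlet eigenvalue among the subsets of a convex set that have a given volume. We prove that, in every dimension and for every volume, the optimal set is convex and is unique up to translation. This answers the convexity question raised by Henrot for this problem. The result also holds in the presence of a convex potential. The proof is of guess-and-verify type. We construct a log-concave critical point of a regularized problem, and we compare it with an arbitrary competitor by means of a concave envelope and a transport map adapted to that envelope.
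\end{abstract}

\maketitle

\section{Introduction}

We study a classical shape optimization problem, in which a membrane of prescribed volume must fit inside a given set $D\subset\R^n$, called the \textit{box}, and should have the lowest possible fundamental tone. If $D$ contains a ball of that volume, then the Faber--Krahn inequality gives the answer. Otherwise, the optimal set presses against the walls and is not explicit. For a bounded box, existence is due to \cite{BDM93}, and the regularity of the free boundary has been studied in \cite{BrL09} and \cite{RTV19}. Whether a convex box forces the optimal set to be convex is one of the open problems in Henrot's book; see \cite[Section 3.4]{Hen06}. We know of no earlier solution, even in the plane.

The same question has been asked with the perimeter in place of the eigenvalue. Convexity was obtained in \cite{SZ97} under a great circle condition on the box, and in \cite{AC09} for the Cheeger set. For drops in a convex potential, see \cite{McC98,DPG22} for the planar case and \cite{LM26} for a recent treatment of large masses. The arguments for large masses go through a problem without constraint, for which a comparison principle is available. This route is closed in our problem. Even if the volume is only penalized, the normalization of the eigenfunction remains as a constraint. Taking the convex hull does not help either, since it lowers the eigenvalue but increases the volume.

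Our main contribution is a positive answer to the convexity question, for all dimensions, all volumes and all convex boxes. We also prove that the optimal set is unique up to translation and that, in a bounded box, the volume constraint is equivalent to a linear penalization. No regularity of the free boundary is used.

The main tool comes from stochastic control. In \cite{GMRR24}, the concavity of a resolvent is proved by showing that its concave envelope satisfies a differential inequality. The equation is used at the contact points, and the concavity of the coefficients carries the inequality across the flat pieces of the envelope. This property then feeds a verification argument. For elliptic equations, the envelope method goes back to \cite{ALL97}. We use the same mechanism, but we do not apply it to the solution. If $u=e^{-W/2}$ is a log-concave critical point, we take the concave envelope of the fixed function $|x|^2/2$ over the epigraph of $W$. The resulting inequality (Proposition~\ref{prop:key}) is exactly what is needed to prove that $u$ is a \textit{global} minimizer.

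A second ingredient is mass transportation. Our verification is modelled on Gromov's proof of the isoperimetric inequality (see \cite{MS86}) and on the proof of the logarithmic Sobolev inequality in \cite{CE02}. The new feature is that we transport epigraphs, in coordinates determined by the envelope.

The plan is the following. Section 2 contains the problem and its solution (Theorem~\ref{thm:main}). In Section 3, we study the envelope. In Section 4, we construct the candidate, and in Section 5 we verify its optimality and prove the theorem. Section 6 gives some examples. Two technical proofs are left to the appendices.

\section{Setting, optimization problem and main result}

The following hypotheses are in force throughout. The classical problem corresponds to $V\equiv0$.

\begin{assump}\label{ass:main}
\begin{enumerate}
\item The box $D\subset\R^n$ is a nonempty open convex set.
\item The potential $V\colon\R^n\to[0,\infty)$ is convex.
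\end{enumerate}
\end{assump}

Set $\cR(f)=\int(|\nabla f|^2+Vf^2)\diff x$. For an open or quasi-open set $\Omega$, let $\lambda_1(\Omega)$ be the infimum of $\cR(f)$ over all $f\in H^1_0(\Omega)$ with $\int f^2=1$. Functions are extended by zero to $\R^n$. For $0<m<|D|$, the value of our problem is
\begin{equation}\label{eq:problem}
\begin{split}
\lambda^\ast(m)&=\inf\{\lambda_1(\Omega)\colon \Omega\subset D\text{ quasi-open},\ |\Omega|\leq m\}\\
&=\inf\Big\{\cR(f)\colon f\in H^1_0(D),\ \int f^2=1,\ |\{f\neq0\}|\leq m\Big\}.
\end{split}
\end{equation}
A set attaining the first infimum is called \textit{optimal}. Its first eigenfunction then attains the second one.

\subsection*{Ground states, transport maps and convex functions}

We will use two known results. The first is from \cite[Theorem 6.1]{BL76}.

\begin{lemma}\label{lem:BL}
Let $U\colon\R^n\to\R$ be such that $U-\epsilon|x|^2$ is convex, where $\epsilon>0$. Then the positive ground state of $-\Delta+U$ on $\R^n$ is the product of $e^{-\sqrt\epsilon|x|^2/2}$ and a log-concave function.
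\end{lemma}

The second is Brenier's theorem, in the form given by \cite{McC95} and \cite[Section 4 and Appendix]{McC97}. Unless stated otherwise, Hessians of convex functions are pointwise Hessians, which exist almost everywhere.

\begin{lemma}\label{lem:transport}
Let $\varrho,\varrho'$ be probability densities on $\R^d$. There is a lower semicontinuous convex function $\varphi$ whose gradient pushes $\varrho$ forward to $\varrho'$. Let $\psi$ be its Legendre transform. For $\varrho$-almost every $Y$, the matrix $D^2\varphi(Y)$ is positive definite and
\[
\nabla\psi(\nabla\varphi(Y))=Y,\quad D^2\psi(\nabla\varphi(Y))=D^2\varphi(Y)^{-1},\quad \varrho(Y)=\varrho'(\nabla\varphi(Y))\det D^2\varphi(Y).
\]
\end{lemma}

For such a convex function $\varphi$ and for $L$ large, set $\varphi_L(Y)=\inf_{Y'}\{\varphi(Y')+L|Y-Y'|\}$. This function is convex and $L$-Lipschitz, and it equals $\varphi$ wherever $\varphi$ has a subgradient of norm at most $L$. Hence, in the interior of the domain of $\varphi$, we have $|\nabla\varphi_L|\leq|\nabla\varphi|$ almost everywhere, and $\varphi_L=\varphi$ on any given compact set for $L$ large. The mollification $\varphi_{L,\epsilon}$ of $\varphi_L$ at scale $\epsilon$ is smooth and convex. Its gradient and Hessian are bounded, and they converge almost everywhere to those of $\varphi_L$ as $\epsilon\to0$.

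Here is the solution to our problem.

\begin{theorem}\label{thm:main}
Under Assumptions~\ref{ass:main}, let $0<m<|D|$.
\begin{itemize}
\item Every optimal set coincides, up to a Lebesgue null set, with an optimal set that is open, bounded, convex and of volume $m$. Any two such sets are translates of each other.
\item If $D$ is bounded, then an optimal set exists, and there is $\Lambda>0$ such that the optimal sets are exactly the minimizers of $\lambda_1(\Omega)+\Lambda|\Omega|$ among quasi-open subsets of $D$. Moreover, $\lambda^\ast$ is strictly decreasing and strictly convex on $(0,|D|)$.
\end{itemize}
\end{theorem}

\section{Analytical properties of the concave envelope}\label{sec:envelope}

In this section, $W\colon\R^n\to\R$ and $p\colon\R^{n+1}\to\R$ are smooth functions with the following properties. Such pairs will be constructed in Section~\ref{sec:candidate}.

\begin{assump}\label{ass:W}
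Both functions have at most polynomial growth, $p$ is concave, $D^2W\geq\kappa I$ for some $\kappa>0$, $W(x)/|x|^2\to\infty$ as $|x|\to\infty$, and
\begin{equation}\label{eq:W}
\Delta W(x)-\tfrac12|\nabla W(x)|^2=p(x,W(x)),\quad x\in\R^n.
\end{equation}
\end{assump}

Points of $\R^{n+1}$ are written $X=(x,w)$, vector fields are written $\xi=(\xi_x,\xi_w)$ with $(D\xi)_{ik}=\partial_k\xi_i$, and $e_w=(0,1)$. Set
\[
K=\{(x,w)\colon w>W(x)\},\qquad \diff\mu=e^{-w}\diff X,\qquad \dv_\mu\xi=\dv\xi-\xi_w .
\]
Polynomially bounded functions are $\mu$-integrable on $K$. The concave envelope of $|x|^2/2$ on $K$ is
\[
v(x,w)=\sup\Big\{\tfrac12\sum\alpha_i|x_i|^2\colon \alpha_i\geq0,\ \sum\alpha_i=1,\ \sum\alpha_ix_i=x,\ \sum\alpha_iW(x_i)\leq w\Big\},
\]
where the sums are finite. It is finite and concave, and $v\geq|x|^2/2$. We first describe its flat pieces.

\begin{lemma}\label{lem:contact}
Let $X\in K$, and let $\ell$ be an affine function such that $\ell\geq v$ on $K$ and $\ell(X)=v(X)$. There is a paraboloid $q(x')=w_0+\frac b2|x'-a|^2$, with $b>0$ and $q\leq W$, such that
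\begin{equation}\label{eq:ell}
\ell(x',w')=\tfrac12|x'|^2+\frac{w'-q(x')}{b}.
\end{equation}
Moreover, $X$ is a convex combination $\sum\alpha_iX_i$, with $\alpha_i>0$, of points $X_i=(x_i,W(x_i))$ such that $q(x_i)=W(x_i)$.
\end{lemma}

\begin{proof}
We have $\ell(x',w')\geq|x'|^2/2$ on $\overline K$. Letting $w'\to\infty$ shows that $\partial_w\ell\geq0$, and $\partial_w\ell=0$ is impossible because $x'$ ranges over $\R^n$. Writing $\nabla\ell=(a,1/b)$, we get \eqref{eq:ell} and $q\leq W$.

By Carath\'eodory's theorem, $n+3$ points suffice in the definition of $v(X)$. Along a maximizing sequence, $\alpha_i(W(x_i)-\min W)$ is bounded. Thus $\alpha_i(1+|x_i|^2)\to0$ whenever $|x_i|\to\infty$. Passing to a subsequence and discarding these indices, we see that the supremum is attained. For a maximizer with positive weights,
\[
v(X)=\tfrac12\sum\alpha_i|x_i|^2\leq\sum\alpha_i\ell(X_i)\leq\ell(X)=v(X).
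\]
Both inequalities are equalities, which means that $q(x_i)=W(x_i)$ and $\sum\alpha_iW(x_i)=w$.
\end{proof}

With this notation, define
\[
s=\sqrt{2v(X)-|x|^2},\qquad Z=(z,\zeta)=b\,(x-a,\,w-w_0),\qquad \nu=(z,-1).
\]
We will see shortly that $\ell$ is unique; until then, our estimates hold for every choice of $\ell$. At the contact points, $\nabla W(x_i)=b(x_i-a)$ and $D^2W(x_i)\geq bI$. Therefore
\begin{equation}\label{eq:Zi}
Z_i:=\big(\nabla W(x_i),\tfrac12|\nabla W(x_i)|^2\big)=Z+b(X_i-X),\qquad Z=\sum\alpha_iZ_i,
\end{equation}
and
\begin{equation}\label{eq:s}
s^2=\sum\alpha_i|x_i-x|^2=\frac{2(w-q(x))}{b},\qquad 2\zeta=|z|^2+b^2s^2 .
\end{equation}
Using $D^2W\geq\kappa I$ on one side and $q\leq W$ on the other, we obtain
\begin{equation}\label{eq:gap}
\tfrac12\kappa s^2\leq w-W(x)\leq\tfrac12bs^2 .
\end{equation}
In particular, $s>0$ and $b\geq\kappa$.

\begin{lemma}\label{lem:bounds}
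If $|W|\leq M$ on the closed $\delta$-neighbourhood of $\{W\leq w\}$, then, at $X=(x,w)$,
\begin{equation}\label{eq:local}
b\leq 4M/\delta^2,\qquad \tfrac12|z|^2\leq\zeta\leq 2M^2/\delta^2+b(w+M).
\end{equation}
The quantities $b$, $s$ and $Z$ are polynomially bounded on $K$. If $X\to(x_0,W(x_0))$, then $Z\to(\nabla W(x_0),\frac12|\nabla W(x_0)|^2)$.
\end{lemma}

\begin{proof}
Some contact point, say $x_1$, satisfies $W(x_1)\leq w$. The inequality $q\leq W$ on the sphere of radius $\delta$ around $x_1$ gives $\delta|\nabla W(x_1)|+b\delta^2/2\leq2M$. By \eqref{eq:Zi}, $\zeta=\frac12|\nabla W(x_1)|^2+b(w-W(x_1))$. This proves \eqref{eq:local}. The polynomial bounds follow by taking $\delta=1$ and using \eqref{eq:gap}.

If $X\to(x_0,W(x_0))$, then $s\to0$, while $b$ and $z$ stay bounded. For all $x'$, we have $W(x')\geq q(x')\geq w-\frac12bs^2+z\cdot(x'-x)$. So every limit point of $z$ is a subgradient of $W$ at $x_0$, and we conclude by \eqref{eq:s}.
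\end{proof}

Let $P$ be the projection $(x,w)\mapsto(x,0)$. By \eqref{eq:s}, the matrix
\begin{equation}\label{eq:Q}
Q=\begin{pmatrix}I&z\\ z^T&2\zeta\end{pmatrix}
\quad\text{is positive definite, with}\quad
Q\nu=-b^2s^2e_w,\quad Q^{-1}=P+\frac{\nu\nu^T}{b^2s^2}.
\end{equation}
Note that $b^2s^2\geq2\kappa(w-W(x))$, so $Q^{-1}$ is locally bounded in $K$.

The next proposition is the heart of the paper. The regularity statement is of a known type (see, e.g., \cite{DPF15}); what matters is the precise form of the inequality.

\begin{proposition}\label{prop:key}
We have $v\in C^{1,1}_{\rm loc}(K)$. Almost everywhere in $K$, the matrix $N=-D^2v\geq0$ satisfies
\begin{equation}\label{eq:key}
\pi:=p+\zeta-nb-b\tr(QN)\geq0 .
\end{equation}
\end{proposition}

\begin{proof}
Fix $X$, $\ell$ and the contact points as in Lemma~\ref{lem:contact}. Let $E=\{\sum\theta_iX_i\colon\sum\theta_i=0\}$, let $\Pi$ be the orthogonal projection onto $E^\perp$, and define $L_i\colon\R^n\to\R^{n+1}$ by $L_ie=(e,\nabla W(x_i)\cdot e)$. By \eqref{eq:Zi}, we have $Z_i-Z\in E$. Hence, for $Y=(y,t)\in E^\perp$,
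\[
|L_i^TY|^2=|y+t\nabla W(x_i)|^2=|y|^2+2t\,Y\cdot Z_i=|y|^2+2t\,Y\cdot Z=Y\cdot QY .
\]
In other words, $\Pi L_iL_i^T\Pi=\Pi Q\Pi$ for every $i$. Let $A$ be the inverse of $\Pi Q\Pi$ on $E^\perp$, extended by zero on $E$, and set $\tau_i=L_i^TA$. Then
\[
\Pi L_i\tau_i=\Pi,\qquad \tau_iQ\tau_i^T=L_i^TAL_i .
\]
The last matrix is symmetric and idempotent, so $\tau_iQ\tau_i^T\leq I$.

For $h\in\R^{n+1}$, the vector $h-\sum\alpha_iL_i\tau_ih$ lies in $E$. We write it as $\sum\theta_i(h)X_i$, where the $\theta_i$ are linear and sum to zero. The smooth map
\[
X(h)=\sum(\alpha_i+\theta_i(h))\big(x_i+\tau_ih,\,W(x_i+\tau_ih)\big)
\]
satisfies $X(h)=X+h+O(|h|^2)$, and its weights are positive for small $h$. By the definition of $v$ and by \eqref{eq:ell},
\[
(v-\ell)(X(h))\geq-\frac1b\sum(\alpha_i+\theta_i(h))\,(W-q)(x_i+\tau_ih)=-\tfrac12h\cdot N_0h+o(|h|^2),
\]
where $N_0=b^{-1}\sum\alpha_i\tau_i^T(D^2W(x_i)-bI)\tau_i\geq0$. The inverse function theorem now yields
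\begin{equation}\label{eq:touch}
0\geq(v-\ell)(X+h)\geq-\tfrac12h\cdot N_0h+o(|h|^2).
\end{equation}
Next, we use Equation~\eqref{eq:W} at the contact points, then \eqref{eq:Zi} and the concavity of $p$:
\begin{equation}\label{eq:N0}
b\tr(QN_0)\leq\sum\alpha_i\Delta W(x_i)-nb=\sum\alpha_ip(X_i)+\zeta-nb\leq p(X)+\zeta-nb .
\end{equation}

By \eqref{eq:touch}, $v$ is differentiable at $X$. Since $N_0\leq\tr(QN_0)Q^{-1}$, on any closed ball in $K$ we have $N_0\leq CI$ for some constant $C>0$. By \eqref{eq:touch} again, near each point of the ball, $v+C|X|^2$ lies strictly above its tangent plane at that point, except at the point itself. On a segment, the difference between this function and its chord thus has no interior maximum. So $v+C|X|^2$ is convex on the ball. As $v$ is concave, it is $C^{1,1}_{\rm loc}$. Finally, $N\leq N_0$ wherever $v$ is twice differentiable, and \eqref{eq:key} follows from \eqref{eq:N0}.
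\end{proof}

Since $\nabla v=(a,1/b)$, the functions $b$ and $Z$ are locally Lipschitz in $K$. Define
\[
\sigma=-s,\qquad \Gamma=bQN,\qquad \Sigma=\Gamma+\pi I,\qquad \Theta(y,t)=\frac{1+|y|^2}{2|t|}\quad(y\in\R^n,\ t<0).
\]
By \eqref{eq:key}, $\pi$ and $\tr\Gamma$ are nonnegative and polynomially bounded.

\begin{lemma}\label{lem:algebra}
The function $\sigma$ is locally $C^{1,1}$ and locally uniformly convex in $K$. We have
\begin{equation}\label{eq:sigma}
\nabla\sigma=\frac{\nu}{bs},\qquad D^2\sigma=\frac{Q^{-1}+N}{s},\qquad Z=\nabla\Theta(\nabla\sigma),\qquad DZ=bI+\Gamma .
\end{equation}
Almost everywhere, $\Gamma$ and $\Sigma$ are self-adjoint and nonnegative for the scalar product defined by $D^2\sigma$.
\end{lemma}

\begin{proof}
Differentiating $\sigma^2/2=v-|x|^2/2$ gives $\sigma\nabla\sigma=-\nu/b$ and $\sigma D^2\sigma+\nabla\sigma\nabla\sigma^T=-N-P$. With \eqref{eq:Q}, this proves the first two formulas. For $(y,t)=\nu/(bs)$, a direct computation gives
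\[
\nabla\Theta(y,t)=\Big(\frac y{|t|},\frac{1+|y|^2}{2t^2}\Big)=Z,\qquad D^2\Theta(y,t)=bs\,Q .
\]
Hence $DZ=bs\,QD^2\sigma=bI+\Gamma$. Finally, $D^2\sigma\,\Gamma=\frac bs(N+NQN)$ is symmetric and nonnegative.
\end{proof}

The last property expresses Equation~\eqref{eq:W} as a balance of forces inside $K$. It is an integration by parts, which requires some care near $\partial K$. The proof is given in Appendix~\ref{app:ibp}.

\begin{proposition}\label{prop:ibp}
We have
\begin{equation}\label{eq:energyK}
\int_K(\tr DZ-\zeta)\diff\mu=\frac12\int_{\R^n}|\nabla W|^2e^{-W}\diff x .
\end{equation}
Let $\xi\colon K\to\R^{n+1}$ be locally Lipschitz. If $\xi$ and the negative part of $\tr(\Sigma D\xi)$ are polynomially bounded, then
\begin{equation}\label{eq:stress}
\int_K\big[\tr(\Sigma D\xi)+(b-\pi)\xi_w\big]\diff\mu\leq-\int_K\nabla p\cdot\xi\diff\mu .
\end{equation}
\end{proposition}

\section{A candidate optimal function}\label{sec:candidate}

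In this section and the next one, $D$ is bounded and $\Lambda>0$. Replacing $V$ by $V_L$ with $L$ large does not change it on $D$, so we may assume that $V$ is Lipschitz. We want to minimize
\[
\cJ_\Lambda(f)=\cR(f)+\Lambda|\{f\neq0\}|,\qquad f\in H_0^1(D),\quad\int f^2=1 .
\]
A minimizer exists by the direct method. We regularize the box and the volume term as follows.

Let $d(x)$ be the distance from $x$ to $D$. For an integer $j\geq1$, mollify $V+jd^2$ with an even kernel supported in the ball of radius $1/j$, add $(|x|^2+|x|^4)/j$, and call the result $U_j$. Then $U_j-|x|^2/j$ is smooth and convex, $U_j\to V$ uniformly on $D$, and
\[
V+jd^2+|x|^4/j\leq U_j\leq C_j(1+|x|^4).
\]
Fix a smooth, convex, nondecreasing and Lipschitz function $\gamma$ that vanishes on $(-\infty,0]$ and satisfies $\int\gamma(w)e^{-w}\diff w=1$. Set
\[
\gamma_j(w)=\Lambda e^j\gamma(w-j),\qquad g_j(r)=\int_{-\log r}^\infty\gamma_j(w)e^{-w}\diff w .
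\]
Since $g_j'(r)=\gamma_j(-\log r)$, the function $g_j$ is nondecreasing and concave. Also, $g_j(0)=0$ and $g_j(r)=\Lambda$ for $r\geq e^{-j}$. The regularized energy is
\[
\cE_j(f)=\int_{\R^n}\big(|\nabla f|^2+U_jf^2+g_j(f^2)\big)\diff x .
\]
The point of this choice is that $g_j'$ is a convex function of $-\log r$.

\begin{proposition}\label{prop:candidate}
For each $j$, there are a function $u_j=e^{-W_j/2}$, with $\int u_j^2=1$, and a number $\eta_j\leq\cE_j(u_j)<\infty$ such that $W_j$ and
\[
p_j(x,w)=2\big(\eta_j-U_j(x)-\gamma_j(w)\big)
\]
satisfy Assumptions~\ref{ass:W}.
\end{proposition}

\begin{proof}
For $M$ large, let $\mathcal C_M$ be the set of functions $e^{-W/2}$ with $W$ convex, $W\leq M(1+|x|^4)$ and $\int e^{-W}=1$. It contains a fixed Gaussian, so $\inf_{\mathcal C_M}\cE_j\leq C$. In this proof, $C$ may depend on $j$ but not on $M$. A minimizing sequence has a subsequence converging weakly in $H^1$, strongly in $L^2$ and almost everywhere. The corresponding convex functions converge to finite limits on a dense set, hence locally uniformly. By lower semicontinuity, $\cE_j$ has a minimizer $u=e^{-W/2}$ in $\mathcal C_M$.

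Let $U=U_j+\gamma_j(W)$. Then $U-|x|^2/j$ is convex and $0\leq U\leq CM(1+|x|^4)$. Set $\mathcal Q(f)=\int(|\nabla f|^2+Uf^2)$. Since $rg_j'(r)\leq g_j(r)$, we have $\mathcal Q(u)\leq\cE_j(u)$. Let $\hat u=e^{-\hat W/2}$ be the normalized ground state of $-\Delta+U$, and let $\eta=\mathcal Q(\hat u)\geq0$. The function $\hat W$ is $C^2$, and it is uniformly convex by Lemma~\ref{lem:BL}. The concavity of $g_j$ gives
\begin{equation}\label{eq:descent}
\cE_j(\hat u)-\cE_j(u)\leq\mathcal Q(\hat u)-\mathcal Q(u)\leq0 .
\end{equation}

We claim that $\hat u\in\mathcal C_M$ if $M$ is large. The eigenvalue equation reads
\begin{equation}\label{eq:hatW}
\tfrac12|\nabla\hat W|^2=\Delta\hat W+2(U-\eta).
\end{equation}
Multiplying by the square of a cutoff and integrating by parts, we get $\int_{B(x,1)}|\nabla\hat W|^2\leq CM(1+|x|^4)$. By monotonicity of the gradient, $|\nabla\hat W|\geq\frac12|\nabla\hat W(x)|$ on the cone with vertex $x$, axis $\nabla\hat W(x)$ and half-angle $60^\circ$. Hence $|\nabla\hat W(x)|\leq C\sqrt M(1+|x|^2)$. By \eqref{eq:descent}, $\int|x|^4\hat u^2\leq C$, so there is a point $x_0$ with $|x_0|\leq C$ and $\hat W(x_0)\leq C$. It follows that $\hat W\leq C\sqrt M(1+|x|^4)$, which proves the claim.

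Thus, equality holds in \eqref{eq:descent}. As the ground state is simple, $u=\hat u$. Then $W$ is smooth by elliptic regularity, and \eqref{eq:hatW} is Equation~\eqref{eq:W}. It remains to check the growth from below. By \eqref{eq:hatW}, $|\nabla W|^2\geq4(|x|^4/j-\eta)$. For $|x|$ large, the curve of steepest descent from $x$ to the minimum point of $W$ crosses the shell $\{|x|/2<|x'|<|x|\}$. Therefore $W(x)-\min W\geq c|x|^3$ for some $c>0$.
\end{proof}

\section{Verification of optimality}

We first fix $j$ and apply Section~\ref{sec:envelope} to $(W_j,p_j)$, dropping the index from the objects defined there. Let $f\in H^1(\R^n)$ be nonnegative and compactly supported, with $\int f^2=1$. Set
\[
W_f=-2\log f\in(-\infty,\infty],\qquad F=\{(x,w)\colon w>W_f(x)\}.
\]
Then $\mu(F)=\mu(K)=1$. By Sobolev's inequality, $\int_F|X|^2\diff\mu\leq C\int(1+W_f^2)f^2<\infty$. By the definition of $p$,
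\begin{equation}\label{eq:difference}
2\big(\cE_j(f)-\cE_j(u_j)\big)=2\int|\nabla f|^2-\frac12\int|\nabla W|^2e^{-W}+\int_Kp\diff\mu-\int_Fp\diff\mu .
\end{equation}

By Lemma~\ref{lem:algebra}, $\nabla\sigma$ is a locally bi-Lipschitz bijection from $K$ onto an open subset of $\{t<0\}$. The image $\varrho$ of $\mu|_K$ under $\nabla\sigma$ has a positive density on this open set. Let $\varphi$ and $\psi$ be given by Lemma~\ref{lem:transport} for $\varrho$ and $\varrho'=\mu|_F$. Then $\varphi$ is finite on $\nabla\sigma(K)$. Define, almost everywhere in $K$,
\[
S=\nabla\varphi\circ\nabla\sigma,\qquad J=D^2\varphi(\nabla\sigma)\,D^2\sigma .
\]
The map $S$ pushes $\mu|_K$ forward to $\mu|_F$, and the Jacobian equation in Lemma~\ref{lem:transport} becomes
\begin{equation}\label{eq:jacobian}
\log\det J=S_w-w .
\end{equation}
The matrix $J$ is self-adjoint and positive for the scalar product defined by $D^2\sigma$, that is, for the same scalar product as $\Gamma$. This is the reason for composing with $\nabla\sigma$. Set
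\[
\Psi(J)=\tr J-(n+1)-\log\det J .
\]
This is the sum of $r-1-\log r\geq0$ over the eigenvalues $r$ of $J$.

\begin{proposition}\label{prop:verify}
Let $O\subset\R^{n+1}$ be an open set, possibly empty, on which $\psi$ is finite and $M$-Lipschitz. Then
\begin{equation}\label{eq:verify}
2\big(\cE_j(f)-\cE_j(u_j)\big)\geq\int_Kb\,\Psi(J^{-1})\diff\mu+\frac1{2(1+M^2)}\int_{\{x\colon(x,W_f(x))\in O\}}f^2\diff x .
\end{equation}
In particular, $\cE_j(f)\geq\cE_j(u_j)$.
\end{proposition}

\begin{proof}
Denote the last term of \eqref{eq:verify} by $T_O$.

We start with the Dirichlet energy. If $\xi$ is a smooth vector field on $\R^{n+1}$, with $\xi$ and $D\xi$ bounded, then
\begin{equation}\label{eq:green}
\int_F\dv_\mu\xi\diff\mu=\int_{\{f>0\}}\big(-2f\nabla f\cdot\xi_x-f^2\xi_w\big)\diff x\leq2\int|\nabla f|^2-\int_{\{f>0\}}\big(\xi_w-\tfrac12|\xi_x|^2\big)f^2\diff x ,
\end{equation}
where $\xi$ is evaluated at $(x,W_f(x))$ in the integrals over $\{f>0\}$. For the vertical component, the equality follows by integrating in $w$. For the horizontal one, let $\Phi(x,r)=\int_{-2\log r}^\infty\xi_x(x,w)e^{-w}\diff w$. This function is $C^1$ up to $r=0$, with $|\Phi|+|D_x\Phi|\leq Cr^2$ and $\partial_r\Phi=2r\,\xi_x(x,-2\log r)$. So $\Phi(x,f(x))$ is a compactly supported $W^{1,1}$ field, and its divergence has integral zero. The inequality in \eqref{eq:green} is Young's inequality.

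We would like to take $\xi=\nabla\Theta(\nabla\psi)$. For $R\geq1$ and $Y=(y,t)\in\R^{n+1}$, set
\[
\rho=\sqrt{t^2+(1+|y|^2)/R},\qquad \Theta_R(Y)=R(\rho+t)=\frac{1+|y|^2}{\rho-t}.
\]
The function $\Theta_R$ is smooth, convex and Lipschitz, and $\Theta_R\to\Theta$ in $C^2_{\rm loc}(\{t<0\})$ as $R\to\infty$. We have $\nabla_y\Theta_R=y/\rho$ and $\partial_t\Theta_R=(1+|y|^2)/(\rho(\rho-t))$. Since $|t|\leq\rho$, it follows that
\[
\partial_t\Theta_R-\tfrac12|\nabla_y\Theta_R|^2\geq\frac1{2\rho^2}\geq\frac1{2(1+|Y|^2)},\qquad\text{and}\qquad\partial_t\Theta_R\leq\partial_t\Theta\ \text{ on }\{t<0\}.
\]
Apply \eqref{eq:green} to $\xi=\nabla\Theta_R(\nabla\psi_{L,\epsilon})$. Its divergence is the trace of a product of two nonnegative symmetric matrices, so it is nonnegative. Let $\epsilon\to0$ and then $L\to\infty$. We use Fatou's lemma for $\dv\xi$ and for the last integral in \eqref{eq:green}, and bounded convergence for $\int_F\xi_w\diff\mu$. This gives
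\[
\int_F\tr\big(D^2\Theta_R(\nabla\psi)D^2\psi\big)\diff\mu-\int_F\partial_t\Theta(\nabla\psi)\diff\mu\leq2\int|\nabla f|^2-T_O .
\]
Now let $R\to\infty$, using Fatou's lemma again, and change variables by $S$. By Lemma~\ref{lem:transport} and \eqref{eq:sigma}, the two integrands become $\tr(DZ\,J^{-1})$ and $\zeta$. Subtracting \eqref{eq:energyK}, we obtain
\begin{equation}\label{eq:first}
2\int|\nabla f|^2-\frac12\int|\nabla W|^2e^{-W}\geq T_O+\int_K\tr\big((bI+\Gamma)(J^{-1}-I)\big)\diff\mu .
\end{equation}

We turn to the terms involving $p$. Let $\xi=\nabla\varphi_{L,\epsilon}(\nabla\sigma)-X$. Both $\Sigma$ and $D\xi+I$ are self-adjoint and nonnegative for $D^2\sigma$, so $\tr(\Sigma D\xi)\geq-\tr\Sigma$. Hence \eqref{eq:stress} applies. Let $\epsilon\to0$ and then $L\to\infty$. We use Fatou's lemma for the trace and dominated convergence for the other terms, recalling that $|\nabla\varphi_L(\nabla\sigma)|\leq|S|\in L^2(K,\mu)$. Together with the concavity of $p$ and \eqref{eq:jacobian}, this yields
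\begin{equation}\label{eq:second}
\int_Kp\diff\mu-\int_Fp\diff\mu\geq-\int_K\nabla p\cdot(S-X)\diff\mu\geq\int_K\big[\tr(\Sigma(J-I))+(b-\pi)\log\det J\big]\diff\mu .
\end{equation}

The integrands on the right of \eqref{eq:first} and \eqref{eq:second} add up to
\[
\tr\big(\Gamma(J+J^{-1}-2I)\big)+\pi\,\Psi(J)+b\,\Psi(J^{-1}).
\]
The first term is nonnegative, because both factors are self-adjoint and nonnegative for $D^2\sigma$. The second is nonnegative by Proposition~\ref{prop:key}. In view of \eqref{eq:difference}, the proof is complete.
\end{proof}

We now let $j\to\infty$. The two remainder terms in \eqref{eq:verify} allow us to identify all the minimizers of $\cJ_\Lambda$.

\begin{proposition}\label{prop:penalized}
There is an open convex set $\Omega\subset D$ whose normalized positive first eigenfunction $u$ minimizes $\cJ_\Lambda$. Every nonnegative minimizer of $\cJ_\Lambda$ is a translate of $u$.
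\end{proposition}

\begin{proof}
Let $f\geq0$ be a minimizer. We restore the index $j$ and pass to subsequences freely.

\smallskip
\textit{Step 1: a convex minimizer.} By Proposition~\ref{prop:verify},
\[
\cE_j(u_j)\leq\cE_j(f)\leq\cJ_\Lambda(f)+o(1).
\]
Thus $\eta_j\leq C$, the sequence $u_j$ is bounded in $H^1$, and $\int d^2u_j^2\to0$. So $u_j\to u$ weakly in $H^1$, strongly in $L^2$ and almost everywhere, along a subsequence chosen independently of $f$. The limit vanishes outside the convex set $D$, hence $u\in H^1_0(D)$. By lower semicontinuity and Fatou's lemma, $\cJ_\Lambda(u)\leq\liminf\cE_j(u_j)$. Consequently, $u$ is a minimizer and
\begin{equation}\label{eq:deficit}
\cE_j(f)-\cE_j(u_j)\to0 .
\end{equation}

Let $\Omega$ be the interior of the convex hull of the points at which $W_j$ has a finite limit. Then $u=0$ almost everywhere outside $\Omega$. In $\Omega$, the convex functions $W_j$ are locally uniformly bounded above. They thus converge to finite limits almost everywhere in $\Omega$, and therefore locally uniformly, to a convex function $W=-2\log u$. By minimality, $u$ is the first eigenfunction of the convex set $\Omega\subset D$. It vanishes continuously on $\partial\Omega$ (see \cite[Section 8.10]{GT01}), so $W\to\infty$ at $\partial\Omega$. From now on, set
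\[
K=\{(x,w)\colon x\in\Omega,\ w>W(x)\}.
\]
We have $\mu(K)=1$, and each compact subset of $K$ lies in $K_j$ for $j$ large.

\smallskip
\textit{Step 2: uniform estimates.} We claim that, on each compact subset of $K$ and for $j$ large,
\begin{equation}\label{eq:uniform}
b_j\geq c,\qquad|\nabla\sigma_j|\leq C,\qquad cI\leq D^2\sigma_j\leq CI,
\end{equation}
with $c,C>0$ independent of $j$. Fix $w_1>\min W$. For $j$ large, $W_j>w_1$ on the boundary of the compact convex set $\{W\leq w_1+1\}\subset\Omega$, while $W_j<w_1$ at some point of this set. By convexity, this set contains $\{W_j\leq w_1\}$. So \eqref{eq:local} bounds $b_j$ and $|Z_j|$ from above. Equation~\eqref{eq:W} gives $\frac12|\nabla W_j|^2\geq2(d^2-\eta_j)$. By \eqref{eq:Zi}, the sum $\sum\alpha_id(x_i)^2$ is then bounded, and so is $s_j$, by \eqref{eq:s}. The second inequality in \eqref{eq:gap} now bounds both $b_j$ and $s_j$ from below. Hence $Q_j$ and $Q_j^{-1}$ are bounded, and so is $N_j$, by \eqref{eq:key} and $p_j\leq2\eta_j$. The claim follows from \eqref{eq:sigma}.

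Two consequences will be used. First, the measures $\varrho_j$ form a tight family. Second, by \eqref{eq:verify} and \eqref{eq:deficit},
\begin{equation}\label{eq:Jto1}
\text{the eigenvalues of $J_j$ tend to $1$ in measure on compact subsets of $K$.}
\end{equation}

\smallskip
\textit{Step 3: the set $F$ is convex.} Let $\cO$ be the interior of the convex hull of the support of $\mu|_F$. Each $\psi_j$ is finite on $\cO$. Suppose that $B(X_0,3r)\subset\cO$. For a unit vector $e$, the set $F_e=\{X'\in F\colon e\cdot(X'-X_0)>2r\}$ has positive measure. By lower semicontinuity in $e$, there is $\delta>0$ such that $\mu(F_e)\geq2\delta$ for all $e$. Choose $R$ such that $\mu(F\setminus B(X_0,R))\leq\delta$. Let $Y\neq0$ be a subgradient of $\psi_j$ at a point $X\in B(X_0,r)$, and take $e=Y/|Y|$. For almost every $X'\in F_e\cap B(X_0,R)$,
\[
(R+r)|\nabla\psi_j(X')|\geq\nabla\psi_j(X')\cdot(X'-X)\geq Y\cdot(X'-X)\geq r|Y| .
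\]
So $\varrho_j$ gives mass at least $\delta$ to the vectors of norm at least $r|Y|/(R+r)$. By tightness, the $\psi_j$ are uniformly Lipschitz on $B(X_0,r)$. We apply \eqref{eq:verify} and \eqref{eq:deficit} to countably many such balls covering $\cO$, and we find that $(x,W_f(x))\notin\cO$ for almost every $x\in\{f>0\}$.

The open convex set $\cO$ is stable under upward translations. It is therefore the strict epigraph of a convex function $\tilde W\colon\tilde\Omega\to[-\infty,\infty)$, where $\tilde\Omega$ is open and convex. Since $F\subset\cO$ up to a null set, almost every $x\in\{f>0\}$ lies in $\tilde\Omega$ and satisfies $W_f(x)\geq\tilde W(x)$. We have just proved the reverse inequality. In particular, $\tilde W$ is finite somewhere, hence it is finite and locally Lipschitz in $\tilde\Omega$. Then $\Ind_{\{f>0\}}=fe^{\tilde W/2}$ belongs to $H^1_{\rm loc}(\tilde\Omega)$, so it is constant in $\tilde\Omega$. We conclude that $F=\cO$ up to a null set.

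\smallskip
\textit{Step 4: the set $F$ is a translate of $K$.} Fix $X_0\in K$ and a closed ball in $K$ centred at $X_0$. We may assume that $\nabla\sigma_j(X_0)\to Y_0$. By \eqref{eq:uniform}, for $j$ large the images of this ball under $\nabla\sigma_j$ contain a fixed ball $B(Y_0,2r)$. On the latter, the Legendre transforms $\sigma_j^\ast$ are $C^{1,1}$, with bounded gradients and $cI\leq D^2\sigma_j^\ast\leq CI$. The density of $\varrho_j$ there is $e^{-\partial_t\sigma_j^\ast}\det D^2\sigma_j^\ast\geq c$. Since $\int|\nabla\varphi_j|\diff\varrho_j=\int_F|X|\diff\mu$, the convex functions $\varphi_j$ are uniformly Lipschitz on $B=B(Y_0,r)$. After adding constants, we may assume that $\varphi_j\to\varphi$ and $\sigma_j^\ast\to\sigma^\ast$ uniformly on $B$.

By \eqref{eq:Jto1}, $D^2\varphi_j-D^2\sigma_j^\ast\to0$ in measure on $B$. The negative part of this matrix is bounded, so it tends to zero in $L^1(B)$. The singular part of the distributional Hessian of $\varphi_j$ is nonnegative. It follows that $h=\varphi-\sigma^\ast$ is convex on $B$.

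Next, we compare Monge--Amp\`ere measures. By Step 3, all subgradients of $\varphi_j$ at points of $B$ lie in the convex set $\overline\cO$, which equals $F$ up to a null set. Thus, for a Borel set $A\subset B$,
\[
|\partial\varphi_j(A)|=\int_F\Ind_A(\nabla\psi_j)\,e^w\diff\mu=\int_Ae^{\partial_t\varphi_j-\partial_t\sigma_j^\ast}\det D^2\sigma_j^\ast\diff Y .
\]
The exponent is bounded, and it tends to zero in measure by \eqref{eq:jacobian} and \eqref{eq:Jto1}. Monge--Amp\`ere measures converge weakly under locally uniform convergence of convex functions (see \cite[Chapter 1]{Gut01}). Hence $\sigma^\ast+h$ and $\sigma^\ast$ have the same Monge--Amp\`ere measure on $B$. On the other hand, their mollifications satisfy
\[
\det(D^2\sigma^\ast_\epsilon+D^2h_\epsilon)\geq\det D^2\sigma^\ast_\epsilon+c^n\Delta h_\epsilon .
\]
Letting $\epsilon\to0$ gives $\Delta h\leq0$ in the sense of distributions. So the convex function $h$ is affine.

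Now, $S_j-X=(\nabla\varphi_j-\nabla\sigma_j^\ast)\circ\nabla\sigma_j$, and the maps $\nabla\sigma_j$ are uniformly bi-Lipschitz near $X_0$. Hence $S_j-X$ converges in measure to a constant near $X_0$. Since $K$ is connected, a diagonal argument gives a single vector $e$ such that $S_j-X\to e$ in measure on compact subsets of $K$. By \eqref{eq:jacobian} and \eqref{eq:Jto1}, its last coordinate is zero. As $S_j$ pushes $\mu|_{K_j}$ forward to $\mu|_F$, and as $\mu(K_j)=\mu(K)=1$, we get $F=K+e$ up to a null set. This means that $f$ is a translate of $u$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

Suppose that $D$ is bounded. If $f$ minimizes $\cJ_\Lambda$, then so does $|f|$. By Proposition~\ref{prop:penalized}, the volume $|\{f\neq0\}|$ is the same for all minimizers; call it $m(\Lambda)$.

The function $m(\cdot)$ is continuous on $(0,\infty)$. Indeed, let $\Lambda_k\to\Lambda$. The minimal values converge, and a subsequence of minimizers converges weakly in $H^1$ and almost everywhere to a minimizer of $\cJ_\Lambda$. Each of the two terms of the functional is lower semicontinuous and their sum converges, so each of them converges.

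For any ball $B\subset D$, we have $\Lambda m(\Lambda)\leq\lambda_1(B)+\Lambda|B|$. Hence $m(\Lambda)\to0$ as $\Lambda\to\infty$. As $\Lambda\to0$, nonnegative minimizers converge in $L^2$ to the first eigenfunction of $D$, which is positive in $D$. Hence $m(\Lambda)\to|D|$.

Thus, for any $m\in(0,|D|)$, there is $\Lambda>0$ such that $m(\Lambda)=m$. Let $u$ and $\Omega$ be given by Proposition~\ref{prop:penalized}. If $f$ is admissible in \eqref{eq:problem}, then
\[
\cR(f)+\Lambda m\geq\cJ_\Lambda(f)\geq\cJ_\Lambda(u)=\cR(u)+\Lambda m .
\]
So $\Omega$ is optimal, and \eqref{eq:problem} has the same minimizers as $\cJ_\Lambda$. Any optimal set has a first eigenfunction that is a translate of $u$. Up to a null set, it therefore contains a translate of $\Omega$, and it equals this translate because its volume is at most $m$.

Finally, $\lambda^\ast(m')+\Lambda m'>\lambda^\ast(m)+\Lambda m$ for all $m'\neq m$, since otherwise $\cJ_\Lambda$ would have a minimizer of volume $m'$. Hence $\lambda^\ast$ is strictly convex and strictly decreasing. This proves the theorem for bounded boxes. The unbounded case is reduced to this one in Appendix~\ref{app:unbounded}. \qed

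\section{Examples}

In this section, $V\equiv0$.

\subsection{When the box has symmetries}

Suppose that $D$ is invariant under a compact group of orthogonal transformations and that an optimal set exists. Write it as $\Omega_0+x_0$, where $\Omega_0$ is convex with barycentre at the origin. By uniqueness, $\Omega_0$ is invariant under the group. The set of all $x$ such that $\Omega_0+x\subset D$ is closed, convex and invariant, so averaging over the group gives a fixed point in it. Thus some optimal set has all the symmetries of $D$. In a regular polygon or a cube, for instance, every optimal set is a translate of a convex set with the full symmetry of the box.

\subsection{When the box is a strip or a cylinder}

Let $D=\R^k\times D'$, with $D'$ bounded, open and convex. For $R$ large, the optimal sets in $D\cap B(0,R)$ are convex, with volume $m$ and bounded eigenvalue. Their widths, and hence their inradii, are bounded below. So their diameters are bounded, and they can all be translated along $\R^k$ into a fixed ball. The value of the problem in $D\cap B(0,R)$ is then constant for $R$ large, and by truncation it equals the value in $D$. Hence, for every $m>0$, there is an optimal set in $D$. It is convex, unique up to translation and, after a translation, radially symmetric in the first $k$ variables. This example also shows that translations cannot be removed from Theorem~\ref{thm:main}.

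\appendix

\section{Integration by parts in the epigraph}\label{app:ibp}

We prove Proposition~\ref{prop:ibp}. Writing $\Gamma=Q^{1/2}(bQ^{1/2}NQ^{1/2})Q^{-1/2}$ and using \eqref{eq:gap} and \eqref{eq:Q}, we see that, for some $C$ and $k$,
\[
|DZ|+|\Sigma|\leq C(1+|X|)^k\big(1+(w-W(x))^{-1/2}\big).
\]
So the products of $DZ$ and $\Sigma$ with polynomials are $\mu$-integrable on $K$.

Let $H$ be a vector field with bounded support, continuous on $\overline K$ and locally Lipschitz in $K$, with integrable divergence. The divergence theorem on $K+\delta e_w$ gives, as $\delta\to0$,
\begin{equation}\label{eq:flux}
\int_K\dv_\mu H\diff\mu=\int_{\R^n}H(x,W(x))\cdot(\nabla W(x),-1)\,e^{-W(x)}\diff x .
\end{equation}
Let $\chi_R(X)=\chi(w/R)$, where $\chi$ is smooth, $0\leq\chi\leq1$, $\chi=1$ on $(-\infty,1]$ and $\chi=0$ on $[2,\infty)$. The support of $\chi_R$ in $\overline K$ is compact. By Lemma~\ref{lem:bounds}, $Z$ extends continuously to $\overline K$, and on $\partial K$ it agrees with the smooth field
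\[
Z^0(x,w)=\big(\nabla W(x),\tfrac12|\nabla W(x)|^2\big).
\]
Taking $H=\chi_RZ$ and letting $R\to\infty$ proves \eqref{eq:energyK}.

\smallskip
\textit{Lipschitz fields.} If $\xi$ is smooth and compactly supported in $\R^{n+1}$, then
\[
\dv_\mu Z\,\dv_\mu\xi-\tr(DZ\,D\xi)=\dv_\mu\big(Z\dv_\mu\xi-D\xi\,Z\big).
\]
By \eqref{eq:flux}, the integral of the left side over $K$ does not change if $Z$ is replaced by $Z^0$. We can then exchange the roles of the two smooth fields, so this integral is the flux of $\xi\dv_\mu Z^0-DZ^0\xi$. We have $(\nabla W,-1)^TDZ^0=0$, and $\dv_\mu Z^0=p$ on $\partial K$ by \eqref{eq:W}. The flux is therefore that of $p\xi$, and
\[
\int_K\big[\dv_\mu Z\,\dv_\mu\xi-\tr(DZ\,D\xi)\big]\diff\mu=\int_K\big[p\dv_\mu\xi+\nabla p\cdot\xi\big]\diff\mu .
\]
Since $DZ=bI+\Gamma$ and $p-\dv_\mu Z=\pi-b$, this can be written as
\begin{equation}\label{eq:balance}
\int_K\big[\tr(\Sigma D\xi)+(b-\pi)\xi_w+\nabla p\cdot\xi\big]\diff\mu=0 .
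\end{equation}
By extension and mollification, \eqref{eq:balance} holds for all Lipschitz fields on $K$ with bounded support.

\smallskip
\textit{The boundary layer.} Fix $R$. Constants may now depend on $R$, and all estimates are on the support of $\chi_R$. Set
\[
\theta_\delta=\min\big\{1,(s^2/(2\delta)-1)^+\big\},\qquad A_\delta=\{X\in K\colon \delta<s^2/2<2\delta,\ w\leq2R\}.
\]
We have $\nabla\theta_\delta=-(b\delta)^{-1}\nu\,\Ind_{A_\delta}$. By \eqref{eq:gap}, $|A_\delta|\leq C\delta$, and $\chi_R\theta_\delta$ is Lipschitz with compact support in $K$. We claim that
\begin{equation}\label{eq:layer}
\int_K\chi_R\,|\Sigma^T\nabla\theta_\delta|\diff\mu\to0\quad\text{as }\delta\to0 .
\end{equation}
By \eqref{eq:Q}, $\Sigma^T\nu=\pi\nu-b^3s^2Ne_w$. The last coordinate of this vector is $-\beta$, where
\[
\beta=\pi+b^3s^2\,e_w\cdot Ne_w
\]
is a sum of two nonnegative terms. From $N\leq\tr(QN)Q^{-1}$ we get $s^2\|N\|\leq C$. Since $|Ne_w|^2\leq\|N\|\,e_w\cdot Ne_w$, it follows that $|\Sigma^T\nu|\leq C(\beta+\sqrt\beta)$. Now use \eqref{eq:balance} with $\xi=\chi_R(1-\theta_\delta)e_w$. The terms that do not contain $\nabla\theta_\delta$ tend to zero by dominated convergence. Hence so does the remaining one:
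\[
\frac1\delta\int_{A_\delta}\chi_R\,\frac\beta b\diff\mu\to0 .
\]
As $\kappa\leq b\leq C$ and $|A_\delta|\leq C\delta$, the Cauchy--Schwarz inequality gives \eqref{eq:layer}.

\smallskip
\textit{Conclusion.} Let $\xi$ be as in Proposition~\ref{prop:ibp}, and apply \eqref{eq:balance} to $\chi_R\theta_\delta\xi$. The derivatives of the cutoffs contribute
\[
\int_K\big(\chi_R\,\Sigma^T\nabla\theta_\delta+\theta_\delta\,\Sigma^T\nabla\chi_R\big)\cdot\xi\diff\mu ,
\]
which tends to zero when $\delta\to0$ and then $R\to\infty$. Fatou's lemma for $\tr(\Sigma D\xi)$ and dominated convergence for the other terms give \eqref{eq:stress}. \qed

\section{Unbounded boxes}\label{app:unbounded}

Let $D$ be unbounded, so that $|D|=\infty$, and let $f$ attain the second infimum in \eqref{eq:problem}. It suffices to show that $f$ has bounded support. Indeed, any two minimizers are then minimizers in a common box $D\cap B(0,R)$ of volume larger than $m$, and the bounded case applies.

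By truncation, $\lambda^\ast$ is the pointwise limit, as $R\to\infty$, of the value functions of the boxes $D\cap B(0,R)$. It is thus convex and nonincreasing on $(0,\infty)$. Taking a supporting line at $m$, we see that $f$ minimizes $\cJ_\Lambda$ for some $\Lambda\geq0$. If $\Lambda=0$, then $|f|$ is a ground state of $D$ and is positive in $D$, which is impossible. So $\Lambda>0$.

Let $\chi$ be bounded and Lipschitz. The first variation in the direction $\chi^2f$ gives
\begin{equation}\label{eq:cut}
\cR(\chi f)=\lambda^\ast(m)\int\chi^2f^2+\int|\nabla\chi|^2f^2 .
\end{equation}
Set $a(r)=\int_{|x|>r}f^2$ and $\omega(r)=|\{f\neq0\}\cap\{|x|>r\}|$. Suppose that $a(r)\leq1/2$ and $0<h\leq1$. First, let $\chi$ decrease linearly in $|x|$ from $1$ to $0$ between the radii $r$ and $r+h$. Comparing $f$ with $\chi f/\|\chi f\|_2$ in $\cJ_\Lambda$ and using \eqref{eq:cut}, we get $\Lambda\omega(r+h)\leq2a(r)/h^2$. Next, let $\chi$ increase linearly from $0$ to $1$ between the radii $r+h$ and $r+2h$. The Faber--Krahn inequality and \eqref{eq:cut} give
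\[
a(r+2h)\leq C\omega(r+h)^{2/n}\,\cR(\chi f)\leq Ch^{-2-4/n}a(r)^{1+2/n}.
\]
Take $h=2^{-k}$ and $r_{k+1}=r_k+2^{1-k}$ for $k\geq0$. Then $a(r_{k+1})\leq C_1^{k+1}a(r_k)^{1+2/n}$ for some $C_1>1$. If $r_0$ is so large that $a(r_0)^{2/n}\leq C_1^{-1-n/2}$ and $a(r_0)\leq1/2$, then $a(r_k)\leq C_1^{-kn/2}a(r_0)$ by induction. Hence $a(r_0+4)=0$. \qed

\end{document}
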